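\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Tors}{\operatorname{T}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
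\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\length}{\ell}
\setlist[enumerate]{leftmargin=2.6em,itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\title{The Huneke--Wiegand Conjecture for\\ Complete Intersections of Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Huneke--Wiegand conjecture, for modules of arbitrary rank, over one-dimensional complete intersections of codimension two that contain a field or are unramified. If $M$ is torsion-free, has a rank, and $M\otimes_R\Hom_R(M,R)$ is torsion-free, then $M$ is free. More precisely, the length of the torsion is at least the length of $\End_R(M)\chi\subseteq\Ext^2_R(M,M)$ for each Eisenbud operator $\chi$. The difference of these lengths is the order of vanishing of a determinant along an arc in a space of commuting matrices, and a dimension count shows that this determinant has no poles. We also deduce that rigid modules are free over Artinian complete intersections of embedding dimension three containing a field.
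\end{abstract}

\noindent{\small\textbf{2020 Mathematics Subject Classification.} Primary 13D07; Secondary 13C12, 13H10, 14C05.\\
\textbf{Keywords.} Huneke--Wiegand conjecture, complete intersection, rigid module, tensor torsion, Eisenbud operator, commuting matrices.}

\section{Introduction}

Let $R$ be a one-dimensional Gorenstein local domain, let $M$ be a finite torsion-free $R$-module, and write $M^*=\Hom_R(M,R)$. Huneke and Wiegand proved that if $R$ is a hypersurface and $M$ is not free, then $M\otimes_RM^*$ has torsion~\cite{HW}. Their conjecture that the hypersurface hypothesis can be dropped was disproved by Pham~\cite{Pham} and by Christensen, Gerko, and Iyengar~\cite{CGI}. Neither counterexample is a complete intersection. For complete intersections the conjecture has remained open already in codimension two; see~\cite{CDKMS}. We settle that case for rings containing a field and for unramified rings.

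Rings are commutative and Noetherian, and $\length$ denotes length. A finite module \emph{has rank} $r$ if it becomes free of rank $r$ over the total quotient ring. Over a domain every finite module has a rank. We write $\Tors(-)$ for the torsion submodule, and call $M$ \emph{rigid} if $\Ext^1_R(M,M)=0$.

\begin{theorem}\label{thm:main}
Let $(R,\m)$ be a one-dimensional Gorenstein local ring of embedding dimension at most three. Assume that $R$ contains a field, or that its residue characteristic is a nonzerodivisor lying outside $\m^2$. Let $M$ be a finite torsion-free $R$-module with a rank. If $M\otimes_RM^*$ is torsion-free, then $M$ is free.
\end{theorem}

The Gorenstein rings in question are exactly the one-dimensional complete intersections of codimension at most two, subject to the condition on the characteristic. The theorem is a consequence of an inequality. In it, $\chi_g(M)\in\Ext^2_R(M,M)$ is the class of the Eisenbud operator attached to the equation $g$.

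\begin{theorem}\label{thm:ineq}
Let $V$ be a complete discrete valuation ring with uniformizer $t$, and let $R=V[[x,y]]/(f,g)$, where $t,f,g$ is a regular sequence. For every finite torsion-free $R$-module $M$ with a rank,
\begin{equation}\label{eq:core}
 \length\bigl(\Tors(M\otimes_RM^*)\bigr)=\length\bigl(\Ext^1_R(M,M)\bigr)\ \geq\ \length\bigl(\End_R(M)\,\chi_g(M)\bigr).
\end{equation}
\end{theorem}

The same inequality also controls Artinian rings with one more equation.

\begin{theorem}\label{thm:artin}
Let $A$ be an Artinian local complete intersection of embedding dimension at most three that contains a field. Every finite rigid $A$-module is free.
\end{theorem}

To prove~\eqref{eq:core}, we regard $M$ as a free $V$-module with two commuting operators, that is, as a one-parameter family of finite length modules on the plane curves $f=0$. Where such a module has finite projective dimension over its curve, the space of modules is smooth. An equation for the Fitting divisor of the module then determines a generator $\Theta$ of the top exterior power of the tangent space. Section~\ref{sec:count} shows that the remaining locus has codimension at least two when the curve varies as well. Section~\ref{sec:theta} concludes that $\Theta$ has no poles. Section~\ref{sec:proof} identifies its order of vanishing along $M$ with the difference of the two sides of~\eqref{eq:core}. Section~\ref{sec:consequences} treats other Krull dimensions.

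The closest earlier result is the case of ideals in Theorem~\ref{thm:main}, which Christensen, Gerko, and Iyengar proved for equicharacteristic domains~\cite{CGI}. The idea of bringing commuting pairs of matrices into this problem is theirs. Section~\ref{sec:comparison} compares the arguments. We do not settle the conjecture for complete intersections of codimension three or more.

\section{Rigidity and Eisenbud operators}\label{sec:operators}

The equality in~\eqref{eq:core} is well known; see, for instance,~\cite{HIW}. We recall the argument.

\begin{lemma}\label{lem:duality}
Let $R$ be a one-dimensional Gorenstein local ring and $M$ a finite torsion-free module with a rank. Then $\Ext^1_R(M,M)$ is the Matlis dual of $\Tors(M\otimes_RM^*)$.
\end{lemma}

\begin{proof}
Both $M$ and $M^*$ are maximal Cohen--Macaulay, so
\[
 \RHom_R(M\otimes^{\mathbf L}_RM^*,R)\simeq\RHom_R(M,M).
\]
The module $\Tor_1^R(M,M^*)$ has finite length and therefore has no nonzero map to $R$. Hence $\Ext^1_R(M\otimes_RM^*,R)\cong\Ext^1_R(M,M)$. Now apply local duality.
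\end{proof}

Let $S$ be a regular local ring, $f_1,\dots,f_c$ a regular sequence, and $R=S/(f_1,\dots,f_c)$. Lift the differential of a free resolution of a finite $R$-module $M$ to a map $\widetilde\partial$ of free $S$-modules, and write
\begin{equation}\label{eq:operators}
 \widetilde\partial^{\,2}=\sum_i f_i\,\widetilde\chi_i.
\end{equation}
Each $\widetilde\chi_i$ induces a chain map of the resolution, and so a class $\chi_{f_i}(M)\in\Ext^2_R(M,M)$. We use the following standard properties~\cite{Eis,Gul,AS}.
\begin{enumerate}[label=(E\arabic*)]
\item The classes do not depend on the resolution or the lifting, and they are central for Yoneda products. By~\eqref{eq:operators}, an invertible change of the generators $f_i$ changes them by the inverse transpose matrix.
\item If $k$ is the residue field, then $\Ext_R^*(M,k)$ is finitely generated over the polynomial ring in these operators. In particular, $M$ has finite projective dimension if all the $\chi_{f_i}(M)$ vanish.
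\item If $R=Q/(g)$, where $g=f_c$ and $Q=S/(f_1,\dots,f_{c-1})$, there is a long exact sequence
\[
 \cdots\to\Ext^{i-2}_R\xrightarrow{\ \chi_g\ }\Ext^i_R\to\Ext^i_Q\to\Ext^{i-1}_R\xrightarrow{\ \chi_g\ }\Ext^{i+1}_R\to\cdots
\]
for any pair of $R$-modules.
\end{enumerate}

Both lengths in the inequality~\eqref{eq:core} can be read from one periodic complex. Keep the notation of (E3). Choose a surjection $L\to M$ from a finite free $Q$-module, with kernel $F$. Then $gL\subseteq F$. Put
\begin{equation}\label{eq:EH}
 E=\Hom_Q(L,M),\qquad H=\Hom_Q(F,M).
\end{equation}
Let $\rho\colon E\to H$ be restriction, and define $\gamma\colon H\to E$ by $\gamma(\psi)(w)=\psi(gw)$.

\begin{lemma}\label{lem:periodic}
One has $\rho\gamma=0$ and $\gamma\rho=0$, and
\[
 \ker\gamma/\im\rho\cong\Ext^1_R(M,M),\qquad
 \ker\rho/\im\gamma\cong\End_R(M)\,\chi_g(M).
\]
\end{lemma}

\begin{proof}
The composites vanish because $gM=0$. The module $\Omega=F/gL$ is the kernel of $L/gL\to M$, and $\ker\gamma=\Hom_R(\Omega,M)$. This gives the first isomorphism.

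We have $\ker\rho=\End_R(M)$. Multiplication by $g$ identifies $M=L/F$ with $gL/gF$, giving an exact sequence of $R$-modules
\[
 0\longrightarrow M\longrightarrow F/gF\longrightarrow\Omega\longrightarrow0.
\]
Let $\xi\in\Ext^1_R(\Omega,M)=\Ext^2_R(M,M)$ be its class. Applying $\Hom_R(-,M)$ shows that the cokernel of $\gamma\colon H\to\End_R(M)$ is $\End_R(M)\xi$. Take a free resolution of $M$ starting with $L/gL$, and lift its differentials to $Q$. The lift $\widetilde\partial_1$ has image in $F$, and $\xi$ is represented up to sign by $g^{-1}\widetilde\partial_1\widetilde\partial_2$ followed by $L\to M$. By~\eqref{eq:operators}, this is $\chi_g(M)$.
\end{proof}

\section{A dimension count for commuting matrices}\label{sec:count}

In this section $\kappa$ is an algebraically closed field. A pair of commuting $n\times n$ matrices makes $\kappa^n$ a $\kappa[x,y]$-module. An ideal of finite colength in $\kappa[[x,y]]$ is \emph{curvilinear} if it is not contained in $(x,y)^2$.

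\begin{lemma}\label{lem:punctual}
Fix $n\geq1$. Consider triples $(I,X,Y)$, where $I\subset\kappa[[x,y]]$ has colength $n$, and $X,Y$ are commuting nilpotent $n\times n$ matrices such that $I$ annihilates $\kappa^n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The triples with $I$ curvilinear form a set of dimension at most $n^2-1$.
\item The remaining triples form a set of dimension at most $n^2+n-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Up to exchanging the variables, a curvilinear ideal is $(x^n,y-u(x))$ with $u\in x\kappa[x]/(x^n)$. It depends on $n-1$ parameters. For a given such ideal, the triple is determined by the nilpotent matrix $X$, which depends on $n^2-n$ parameters.

(b) Suppose that a nilpotent matrix $X$ has $b$ Jordan blocks. Its centralizer algebra modulo the radical is a product of matrix algebras whose sizes add up to $b$. The nilpotent elements therefore have codimension $b$ in the centralizer. Adding the dimension of the conjugacy class of $X$, we find that commuting nilpotent pairs with this Jordan type form a set of dimension $n^2-b$.

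Now let $I$ be non-curvilinear. If $X$ had a single block, then $Y$ would be a polynomial in $X$, and the annihilator of $\kappa^n$ would be curvilinear of colength $n$. It would then equal $I$. Thus $b\geq2$, and the pairs $(X,Y)$ that occur form a set of dimension at most $n^2-2$.

The same bound applies to the matrices of $x$ and $y$ on $\kappa[[x,y]]/I$. The ideals $I$ correspond to orbits of such pairs together with a cyclic vector, and $\mathrm{GL}_n$ acts freely on these data. The non-curvilinear ideals therefore depend on at most $(n^2-2)+n-n^2=n-2$ parameters. Adding the two bounds proves (b).
\end{proof}

Fix integers $m\geq1$ and $e\geq m+1$. Let $P$ be the affine space of polynomials in $x,y$ of degree at most $e$, and put
\[
 q=\dim P,\qquad \nu=2q+m^2-m.
\]
Polynomials of degree less than $c$ span every quotient of $\kappa[x,y]$ of dimension $c$. Hence $P$ surjects onto every quotient of dimension at most $m+2$.

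\begin{proposition}\label{prop:count}
Consider tuples $(f,h,I,X,Y)$, where $I\subset\kappa[x,y]$ has colength $m$, the polynomials $f,h\in P$ lie in $I$, and $X,Y$ are commuting $m\times m$ matrices such that $I$ annihilates $\kappa^m$. Impose the following conditions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The modules $\kappa^m$ and $\kappa[x,y]/I$ have the same length at every point of the plane.
\item One has $f\in\m_z^2$ for some point $z$ in the support of $\kappa[x,y]/I$.
\end{enumerate}
The resulting set has dimension at most $\nu-2$.
\end{proposition}

\begin{proof}
It suffices to treat tuples whose support consists of $s$ points $z_1,\dots,z_s$ with prescribed lengths $n_1,\dots,n_s$, with $z=z_1$ in (ii), and with a prescribed set of points at which $I$ is curvilinear.

The points contribute $2s$ parameters. The decomposition of $\kappa^m$ into its local parts contributes $m^2-\sum n_i^2$. By Lemma~\ref{lem:punctual}, the local ideal and the local matrices at $z_i$ contribute at most $n_i^2+n_i-2-\delta_i$, where $\delta_i=n_i-1$ in the curvilinear case and $\delta_i=2$ otherwise. Finally, $h$ contributes $q-m$ and $f$ contributes $q-m-c$, where
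\[
 c=\dim_\kappa I/(I\cap\m_{z_1}^2)\leq2.
\]
The total is $\nu-c-\sum\delta_i$, and every $\delta_i$ is nonnegative.

If $n_1=1$, then $c=2$. If $n_1\geq2$ and $I$ is curvilinear at $z_1$, then $c=1$ and $\delta_1\geq1$. In the remaining case $\delta_1=2$. Thus $c+\delta_1\geq2$ in all cases.
\end{proof}

\section{A determinant without poles}\label{sec:theta}

Let $V$ be a complete discrete valuation ring with fraction field $K$. Keep $m,e,q,\nu$ as above. All schemes in this section are of finite type over $V$, and $P$ now denotes the corresponding affine space over $V$.

Let $\cQ$ be the scheme of triples $(f,X,Y)$ in which $f\in P$ is nonzero in every fiber, $X,Y$ are commuting $m\times m$ matrices, and $f(X,Y)=0$. It carries a flat family of plane curves $C=\{f=0\}$ and an $\cO_C$-module $\cM$, which is free over $\cO_\cQ$ with a basis $v_1,\dots,v_m$. Define $\cF$ by the exact sequence
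\begin{equation}\label{eq:F}
 0\longrightarrow\cF\longrightarrow\cO_C^m\longrightarrow\cM\longrightarrow0,
\end{equation}
in which the standard basis maps to $v_1,\dots,v_m$. We use the same letters for that standard basis. The sheaf $\cF$ is flat over $\cQ$, its formation commutes with base change, and it is generated by the $2m$ sections
\begin{equation}\label{eq:generators}
 xv_j-Xv_j,\qquad yv_j-Yv_j\qquad(1\leq j\leq m).
\end{equation}

Let $\cQ^\circ\subseteq\cQ$ be the locus over which $\cF$ is locally free. It is open, since $\cF$ is flat over $\cQ$ and can fail to be locally free only on the support of $\cM$, which is finite over $\cQ$. It contains every point at which the curve is smooth along the support of $\cM$. Over $\cQ^\circ$, the determinant of $\cF\to\cO_C^m$ identifies $\bigwedge^m\cF$ with the ideal of a closed subscheme $D\subset C$.

\begin{lemma}\label{lem:smooth}
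The scheme $\cQ^\circ$ is smooth over $V$ of relative dimension $q+m^2$. The subscheme $D$ is finite and flat of degree $m$ over $\cQ^\circ$, and its ideal annihilates $\cM$. In each geometric fiber, $\cO_D$ and $\cM$ have the same length at every point.
\end{lemma}

\begin{proof}
Take a point of $\cQ^\circ$ with values in an Artinian local ring. Over the semilocal ring of $C$ along the support, $\cM$ is the cokernel of an $m\times m$ matrix that is injective on the closed fiber. Given a thickening of the base and any lifting of $f$, lift this matrix arbitrarily. The new cokernel is flat over the base, with basis $v_1,\dots,v_m$. Hence $\cQ^\circ\to P$ is smooth. Its relative tangent space is that of the quotient~\eqref{eq:F}, namely $\Hom(\cF,\cM)$, which has dimension $m^2$.

The determinant of a square presentation matrix annihilates its cokernel. It is a nonzerodivisor in every fiber and has the same support as $\cM$, so $D$ is flat and finite. An injective square matrix over a one-dimensional local ring has the same colength as its determinant~\cite[Appendix~A.2]{Ful}. This gives the assertion about lengths, and with it the degree.
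\end{proof}

Next let
\[
 \cZ\subseteq P\times P\times\Hilb^m(\mathbb A^2_V)\times\Mat_m\times\Mat_m
\]
be the locally closed subscheme of tuples $(f,h,I,X,Y)$ such that
\begin{equation}\label{eq:Z}
 f,h\in I,\qquad f,h\text{ generate }I/I^2,\qquad XY=YX,\qquad I\cM=0.
\end{equation}
The second condition is open and the others are closed. There is a natural map $\cZ\to\cQ$. Let $\cZ'$ be the preimage of $\cQ^\circ$, and let $\cZ^\circ$ be the closed subscheme of $\cZ'$ on which $I$ is the ideal of $D$.

Thus $\cZ^\circ$ is an open subscheme of the rank $q-m$ vector bundle over $\cQ^\circ$ formed by the polynomials $h\in P$ that vanish on $D$. By Lemma~\ref{lem:smooth}, it is smooth over $V$ of relative dimension $\nu$.

We now define $\Theta$ on $\cZ^\circ$. There the invertible $\cO_D$-module $\bigwedge^m(\cF|_D)$ is the conormal module of $D$ in $C$, and $h$ generates it. Since $D$ is finite over the base, we can choose, locally on $\cZ^\circ$, a basis $e_1,\dots,e_m$ of $\cF|_D$ with
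\begin{equation}\label{eq:normalized}
 e_1\wedge\dots\wedge e_m=h.
\end{equation}
Evaluation on this basis gives an isomorphism $\Hom(\cF,\cM)\cong\cM^m=\cO^{m^2}$. Evaluation on the generators~\eqref{eq:generators} gives a map
\[
 \iota\colon\Hom(\cF,\cM)\longrightarrow\cM^{2m}=\cO^{2m^2}.
\]
Together they give a $2m^2\times m^2$ matrix. Let $\Theta$ be the vector of its maximal minors.

\begin{lemma}\label{lem:welldefined}
The vector $\Theta$ is independent of the basis satisfying~\eqref{eq:normalized}. Its coordinates are therefore regular functions on $\cZ^\circ$.
\end{lemma}

\begin{proof}
Two such bases differ by a matrix $U\in\mathrm{SL}_m(\cO_D)$. It acts on $\cM^m$ as a block matrix with pairwise commuting blocks. The determinant of such a block matrix is the determinant of $\det U$ acting on $\cM$, which is $1$.
\end{proof}

\begin{proposition}\label{prop:integral}
Let $\alpha\colon\Spec V\to\cZ$ be a section whose restriction $\alpha_K$ to $\Spec K$ factors through $\cZ^\circ$. Then all coordinates of $\Theta(\alpha_K)$ belong to $V$.
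\end{proposition}

\begin{proof}
Let $\cY^\circ$ be the connected component of $\cZ^\circ$ containing $\alpha_K$, and let $\cY$ be its closure in $\cZ$ with the reduced structure. Then $\cY$ is integral and flat over $V$, its generic fiber has dimension $\nu$, and $\alpha$ factors through it. Since $\cZ^\circ$ is closed in the open subscheme $\cZ'$, we have $\cY\cap\cZ'=\cY^\circ$.

We claim that the geometric points of $\cY\setminus\cY^\circ$ satisfy both conditions of Proposition~\ref{prop:count}. For indeterminates $a,b$, consider the characteristic polynomials of $ax+by$ on $\cM$ and on $\cO[x,y]/I$. By Lemma~\ref{lem:smooth} they agree on $\cY^\circ$, and hence on $\cY$. At a geometric point, their linear factors record the points of the support with their lengths. This gives (i). Outside $\cZ'$ the sheaf $\cF$ is not locally free, so the curve is singular at some point of the support. This gives (ii).

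Consequently, both fibers of $\cY\setminus\cY^\circ$ over $\Spec V$ have dimension at most $\nu-2$. Let $\widetilde\cY$ be the normalization of $\cY$, which is finite over $\cY$ because $V$ is excellent. By the dimension formula~\cite[Theorem~15.6]{Mat}, a point of codimension one in $\widetilde\cY$ has transcendence degree $\nu-1$ if it lies in the generic fiber, and $\nu$ if it lies in the special fiber. All such points therefore lie over $\cY^\circ$. By normality, each coordinate $\theta$ of $\Theta$ extends to a regular function on $\widetilde\cY$.

Choose an affine open subset $\Spec B\subseteq\cY$ through which $\alpha$ factors. Then $\theta$ satisfies a monic equation with coefficients in $B$. Evaluating this equation at $\alpha_K$ shows that $\theta(\alpha_K)\in K$ is integral over $V$. Hence it lies in $V$.
\end{proof}

\section{The torsion inequality}\label{sec:proof}

For two $V$-lattices $\Lambda,\Lambda'$ in the same $K$-vector space, put
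\[
 [\Lambda:\Lambda']=\length\bigl(\Lambda/(\Lambda\cap\Lambda')\bigr)-\length\bigl(\Lambda'/(\Lambda\cap\Lambda')\bigr).
\]
This is the valuation of the determinant of any linear map carrying $\Lambda$ onto $\Lambda'$.

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
By Lemma~\ref{lem:duality}, only the inequality remains. We may assume that $M$ has rank $r\geq1$. The ring $R$ is finite and free over $V$, with the same residue field, so lengths over $R$ and over $V$ agree. Its total quotient ring is $R_K=R\otimes_VK$, and $M_K=M\otimes_VK$ is free of rank $r$ over $R_K$. The module $M$ is free over $V$, of rank
\[
 m=r\cdot\operatorname{rank}_VR.
\]

\emph{Step 1: polynomial equations.}
Let $\n=(t,x,y)\subset V[x,y]$, and let $J$ be the kernel of the surjection $V[x,y]\to R$. Then $JV[[x,y]]=(f,g)$. Choose $a\geq1$ such that $\n^a$ annihilates the finite length module $\Ext^2_R(M,M)$. Replace $f$ and $g$ by elements of $J$ congruent to them modulo $\n^a(f,g)$. The new elements generate $J_\n$, and by (E1) the class $\chi_g(M)$ is unchanged. We may thus assume that $f,g$ are polynomials and that
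\[
 R=Q/(g),\qquad Q=V[x,y]_\n/(f).
\]

\emph{Step 2: the arc.}
Fix a $V$-basis $v_1,\dots,v_m$ of $M$, and let $X,Y$ be the matrices of $x,y$. Put $h=g^r$. The local ring $Q/(h)$ has a filtration with $r$ factors isomorphic to $R$, so it is free of rank $m$ over $V$. By Nakayama's lemma it is a quotient of $V[x,y]$; let $I$ be the kernel. Then $f,h$ generate $I/I^2$, and $IM=0$. Taking $e$ large enough, we obtain a point
\[
 \alpha=(f,h,I,X,Y)\in\cZ(V).
\]

Let $L=Q^m\to M$ be the surjection given by $v_1,\dots,v_m$, and let $F$ be its kernel. Let $Q'$ be the semilocalization of $Q$ at the minimal primes of $(g)$. Then $Q'/(g)=R_K$, and $Q'$ is the semilocal ring of the curve $f=0$ over $K$ along the support of $M_K$.

The surjection $L\otimes_QQ'\to M_K\cong R_K^r$ lifts to a surjection onto $(Q')^r$. Its kernel is projective of constant rank over a semilocal ring, and so is free. Therefore $L\otimes_QQ'$ has a basis $b_1,\dots,b_m$ such that $b_1,\dots,b_r$ map to a basis of $M_K$ over $R_K$ and the other $b_i$ map to zero. After multiplying $b_1$ by a unit, we may assume that
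\begin{equation}\label{eq:detone}
 b_1\wedge\dots\wedge b_m=v_1\wedge\dots\wedge v_m.
\end{equation}
The module $F\otimes_QQ'$ is free on the elements
\begin{equation}\label{eq:basis}
 e_i=gb_i\quad(i\leq r),\qquad e_i=b_i\quad(i>r),
\end{equation}
whose determinant is $g^r=h$. Thus $\alpha_K$ lies in $\cZ^\circ$, and the basis~\eqref{eq:basis} satisfies~\eqref{eq:normalized}.

\emph{Step 3: the valuation of $\Theta$.}
Let $E$ and $H$ be as in~\eqref{eq:EH}. They are lattices in the $K$-vector spaces
\[
 E_K=\Hom_{Q'}(L\otimes_QQ',M_K),\qquad H_K=\Hom_{Q'}(F\otimes_QQ',M_K),
\]
both of dimension $m^2$. Define two more lattices by
\[
 E'=\{\theta\in E_K:\theta(b_i)\in M\text{ for all }i\},\qquad
 H'=\{\psi\in H_K:\psi(e_i)\in M\text{ for all }i\}.
\]
By~\eqref{eq:detone} and the block determinant formula used in Lemma~\ref{lem:welldefined},
\begin{equation}\label{eq:Eindex}
 [E:E']=0.
\end{equation}

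The elements~\eqref{eq:generators} generate $F$. Hence $\iota$ is injective on $H_K$, and $H=\iota^{-1}(V^{2m^2})$. So $\iota(H)$ is a direct summand of $V^{2m^2}$, and the matrix of $\iota$ in a basis of $H$ has a maximal minor that is a unit. By definition, $\Theta(\alpha_K)$ consists of the maximal minors of $\iota$ in a basis of $H'$. The least valuation of its coordinates is therefore $[H:H']$. Proposition~\ref{prop:integral} gives
\begin{equation}\label{eq:Hindex}
 [H:H']\geq0.
\end{equation}

\emph{Step 4: the periodic complex.}
Use the bases $b_i$ and $e_i$ to identify each of $E'$ and $H'$ with $M^r\oplus M^{m-r}$. By~\eqref{eq:basis}, the maps of Lemma~\ref{lem:periodic} become
\[
 \rho(u,w)=(0,w),\qquad\gamma(u,w)=(u,0).
\]
Thus $(E',H')$ is an exact two-periodic complex. For large $n$, the exact complex $(t^nE',t^nH')$ is a subcomplex of $(E,H)$, and the quotient complex has terms of finite length and the same homology as $(E,H)$. In a two-periodic complex of finite length modules, the difference of the lengths of the two homology modules equals the difference of the lengths of the two terms. Lemma~\ref{lem:periodic} now yields
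\begin{align*}
 \length\bigl(\Ext^1_R(M,M)\bigr)-\length\bigl(\End_R(M)\chi_g(M)\bigr)
 &=\length(H/t^nH')-\length(E/t^nE')\\
 &=[H:H']-[E:E'].
\end{align*}
By~\eqref{eq:Eindex} and~\eqref{eq:Hindex}, this is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:duality}, $M$ is rigid. Completion preserves rigidity, the rank, and the maximal Cohen--Macaulay property, and it reflects freeness. So we may assume that $R$ is complete.

If $R$ contains a field, use prime avoidance to choose a nonzerodivisor $t\in\m\setminus\m^2$, and put $V=k[[t]]$ for a coefficient field $k$. Otherwise let $t$ be the residue characteristic and let $V$ be a Cohen ring. In either case $\m$ is generated by $t$ and two further elements, so $R$ is a quotient of $V[[x,y]]$. A Gorenstein ideal of height two in a regular local ring is generated by a regular sequence. Hence $R=V[[x,y]]/(f,g)$ as in Theorem~\ref{thm:ineq}.

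Inequality~\eqref{eq:core} gives $\chi_g(M)=0$. Exchanging $f$ and $g$ gives $\chi_f(M)=0$. By (E2), $M$ has finite projective dimension. Since it is maximal Cohen--Macaulay, it is free.
\end{proof}

\begin{remark}
The rank hypothesis is necessary. In characteristic different from two, the module $R/(x-t)$ over $R=k[[t,x,y]]/(x^2-t^2,y^2-t^2)$ is torsion-free, rigid, and not free. The proof uses the rank in Step~2, where it makes the Fitting divisor of $M_K$ the generic fiber of the complete intersection $f=g^r=0$.
\end{remark}

\section{Consequences in other dimensions}\label{sec:consequences}

The passage to higher dimension is the usual one, going back to Auslander~\cite{Aus}.

\begin{corollary}\label{cor:higher}
Let $R$ be a domain that is the quotient of a regular local ring containing a field by a regular sequence of length at most two. If $M$ is a finite torsion-free $R$-module and $M\otimes_RM^*$ is reflexive, then $M$ is free.
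\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} applies to the localizations at primes of height one. Hence the natural map $M\otimes_RM^*\to\End_R(M)$ is an isomorphism in codimension at most one. Its source satisfies $(S_2)$ and its target is torsion-free, so it is an isomorphism. The identity of $M$ then factors through a free module.
\end{proof}

For the Artinian case we first restate~\eqref{eq:core} for modules of finite length.

\begin{proposition}\label{prop:euler}
Let $S=k[[t,x,y]]$ for a field $k$, and let $Q=S/(f)$ with $f$ a nonzero nonunit. For a $Q$-module $N$ of finite length, put $a_i=\length(\Ext^i_Q(N,N))$. Then
\begin{equation}\label{eq:euler}
 a_0-a_1+a_2-a_3\leq0.
\end{equation}
If $\sigma$ denotes the length of $\End_Q(N)\chi_f(N)\subseteq\Ext^2_Q(N,N)$, then
\begin{equation}\label{eq:a1}
 a_1\geq2a_0-\sigma.
\end{equation}
\end{proposition}

\begin{proof}
The minimal resolution of $N$ over $Q$ is eventually given by a matrix factorization~\cite{Eis}, and $\Ext^i_Q(N,-)$ has period two for $i\geq3$. The function
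\[
 N'\longmapsto\length(\Ext^4_Q(N,N'))-\length(\Ext^3_Q(N,N'))
\]
is therefore additive on modules of finite length. It vanishes on $k$, so $a_3=a_4$.

Choose a nonunit $g\in S$ that annihilates $N$ and is a nonzerodivisor on $Q$, and put $R=Q/(g)$. After a change of coordinates, $t,f,g$ is a regular sequence. Write
\[
 b_i=\length(\Ext^i_R(N,N)),\qquad c_i=\length(\chi_g\Ext^i_R(N,N)),
\]
with both numbers zero for $i<0$. By (E3),
\begin{equation}\label{eq:les}
 a_i=(b_i-c_{i-2})+(b_{i-1}-c_{i-1}).
\end{equation}
It follows that $a_3-a_2+a_1-a_0=b_3-c_2$.

Let $M$ be a first syzygy of $N$ over $R$. It is torsion-free and has a rank. Define $a_i',b_i',c_i'$ for $M$ in the same way. Since $\Ext^{>0}_R(M,R)=0$, dimension shifting and (E1) give $b_i'=b_i$ and $c_i'=c_i$ for $i\geq2$. Since $R$ has finite projective and injective dimension over $Q$, we also have $a_i'=a_i$ for large $i$. The first syzygy of $M$ over $Q$ is maximal Cohen--Macaulay, so $a_i'$ has period two for $i\geq2$. Thus $a_2'=a_4=a_3=a_3'$. Formula~\eqref{eq:les} for $M$, in degrees two and three, turns this into
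\[
 b_3-c_2=b_3'-c_2'=b_1'-c_0'.
\]
The right side is nonnegative by Theorem~\ref{thm:ineq}. This proves~\eqref{eq:euler}.

For~\eqref{eq:a1}, apply (E3) to $S\to Q$, with all Ext modules taken from $N$ to $N$. Let
\[
 \partial_i\colon\Ext^i_S\longrightarrow\Ext^{i-1}_Q\longrightarrow\Ext^{i-1}_S
\]
be the composite of the maps in that sequence. The exact pieces
\[
 \Ext^1_S\to\Ext^0_Q\xrightarrow{\chi_f}\Ext^2_Q
 \qquad\text{and}\qquad
 \Ext^3_S\to\Ext^2_Q\xrightarrow{\chi_f}\Ext^4_Q\to0
\]
show that $\operatorname{rank}_k\partial_1=a_0-\sigma$ and $a_2-a_4\geq\operatorname{rank}_k\partial_3$.

Up to sign, $\partial$ is induced by the graded commutator with a null-homotopy for $f$ on an $S$-free resolution of $N$. It is thus a derivation of the Yoneda algebra, up to signs. For $u\in\Ext^1_S$ and $w\in\Ext^3_S$ we have $uw=0$, and so $\partial(u)w=\pm u\,\partial(w)$. Hence $\partial_1$ and $\partial_3$ are adjoint, up to sign, under the Serre duality pairings $\Ext^i_S\times\Ext^{3-i}_S\to k$. They have the same rank. Therefore
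\[
 a_2-a_3=a_2-a_4\geq a_0-\sigma,
\]
and~\eqref{eq:a1} follows from~\eqref{eq:euler}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:artin}]
Write $A=S/(f_1,f_2,f_3)$ with $S=k[[t,x,y]]$. Let $N$ be a finite rigid $A$-module, and put
\[
 W_i=\End_A(N)\,\chi_{f_i}(N)\subseteq\Ext^2_A(N,N).
\]
Apply Proposition~\ref{prop:euler} to $Q=S/(f_1)$. The change of rings spectral sequence for $Q\to A$ gives an exact sequence
\[
 0=\Ext^1_A(N,N)\to\Ext^1_Q(N,N)\to\End_A(N)^2\xrightarrow{(\chi_{f_2},\chi_{f_3})}\Ext^2_A(N,N)\to\Ext^2_Q(N,N).
\]
Hence $a_1=2a_0-\length(W_2+W_3)$. The last map kills $W_2+W_3$ and, by~\eqref{eq:operators}, carries $W_1$ onto the module whose length is $\sigma$. Inequality~\eqref{eq:a1} therefore gives
\begin{equation}\label{eq:W}
 \length(W_2+W_3)\leq\sigma\leq\length(W_1)-\length\bigl(W_1\cap(W_2+W_3)\bigr).
\end{equation}
The inequality between the outer terms holds for every ordering of the indices. It shows first that the three $W_i$ have the same length, and then that $W_2=W_2+W_3=W_3$. By symmetry all three coincide. The right side of~\eqref{eq:W} is then zero, so all the $W_i$ vanish. By (E2), $N$ has finite projective dimension, and hence is free.
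\end{proof}

\section{Comparison with related work}\label{sec:comparison}

Christensen, Gerko, and Iyengar~\cite{CGI} show that a rigid ideal is principal in an equicharacteristic one-dimensional Gorenstein domain of embedding dimension at most three. They reduce the ideal modulo a parameter and apply a theorem of Neubauer and Saltman~\cite{NS} on commuting $n\times n$ matrices whose centralizer has dimension exactly $n$. That condition on the centralizer is specific to rank one. Our proof keeps the whole one-parameter family and lets the plane curve vary with the module, which removes the restriction on the rank and gives the bound~\eqref{eq:core}. The count by Jordan type in Lemma~\ref{lem:punctual} is the standard one from the study of nilpotent commuting pairs and punctual Hilbert schemes; see Baranovsky~\cite{Bar} and Premet~\cite{Pre}.

Other positive results over complete intersections restrict the module. Celikbas~\cite{Cel} treats modules with bounded Betti numbers, and Garc\'ia-S\'anchez and Leamer~\cite{GL} treat two-generated monomial ideals of complete intersection numerical semigroup rings. Both allow any codimension. Theorem~\ref{thm:main} restricts the codimension, but makes no assumption on generators, gradings, or Betti numbers.

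Dao asked whether rigid modules over Artinian Gorenstein algebras are free. B\"ohmler and Marczinzik~\cite{BM} gave a counterexample of embedding dimension $14$, which is not a complete intersection. Theorem~\ref{thm:artin} answers the question affirmatively for complete intersections of codimension at most three.

Two cases of the Huneke--Wiegand conjecture for complete intersections are left open. In codimension at least three one needs three or more commuting matrices, and the count in Section~\ref{sec:count} does not apply. In codimension two, our method does not cover ramified rings whose completion has no presentation as in Theorem~\ref{thm:ineq}.

\end{document}
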